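# Thin quantum representations and their kernels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the kernel of the level 5 quantum representation of the genus 3 mapping class group is generated by fifth powers of Dehn twists, and that its image is thin. The same holds in genus 2 at level 7, modulo the hyperelliptic involution. We also determine the kernel for several punctured surfaces, including the five-punctured sphere at every prime level. As an application, no braid of six Fibonacci anyons is a leakage-free entangling gate.

## 1. Introduction

Let $S$ be a closed oriented surface of genus $g$ with $n$ marked points. Let $\Gamma=\Gamma_{g,n}$ be its pure mapping class group, and put $d=3g-3+n$. For a prime $p\ge5$, let $\Gamma[p]$ be the subgroup generated by the $p$-th powers of all Dehn twists. The $SO(3)$ theory of [BHMV], with colour 2 at every marked point, gives a representation
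$$\rho:\Gamma\to PGL(V)$$
which is trivial on $\Gamma[p]$. For $p=5$ it is the Fibonacci representation.

The image lies in an arithmetic group $\Lambda$, the projective unitary group of a Hermitian lattice over $\mathbb Z[\zeta_p]$ [GM]. For closed surfaces of genus at least 2 it is Zariski dense [LW, F1]. Density with marked points is studied in [FL, DGS]. Density and strong approximation give many finite quotients of mapping class groups [F1, MR] and of Burnside-type surface groups [FL]. They leave open two basic questions [F2, §2.1]:

1. Is $\ker\rho$ equal to $\Gamma[p]$?
2. Does $\rho(\Gamma)$ have finite index in $\Lambda$, or is it *thin*, that is, Zariski dense and of infinite index?

**Previous results.** Deroin and Marché [DM] treated $p=5$ with
$$(g,n)=(0,4),\ (0,5),\ (1,2),\ (1,3),\ (2,1),$$
extending work of Deligne–Mostow, Hirzebruch and Livné. In these cases $\rho$ is the holonomy of a compact complex hyperbolic orbifold. Its kernel is therefore $\Gamma[5]$ and its image is a rank one lattice.

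For closed surfaces, Detcherry and Santharoubane [DS] gave upper bounds on the kernel. For example, if $g\ge3$ it lies in the group generated by $\Gamma[p]$ and the separating twists. To my knowledge, neither question had been answered for any closed surface of genus at least 2 at any prime level $p\ge5$.

**Theorem A.** *Suppose that one of the following holds:*

* *(I) $p=5$ and $3\le 2g-2+n\le5$;*
* *(II) $p=7$ and $(g,n)=(2,0)$;*
* *(III) $p\ge7$ is any prime and $(g,n)=(0,5)$.*

*Put $a=\dim V-d$.*

1. *In cases (I) and (III), $\ker\rho=\Gamma[p]$. In case (II), $\ker\rho$ is generated by $\Gamma[7]$ and the hyperelliptic involution.*
2. *For a suitable root of unity, $\rho(\Gamma)$ is a discrete subgroup of $PU(a,d)$. It acts properly and cocompactly, by holomorphic isometries, on a Kähler manifold diffeomorphic to $\mathbb R^{2d}$.*
3. *If $a\ge2$, then $\rho(\Gamma)$ has infinite index in $\Lambda$.*

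The three cases of (I) with $2g-2+n=3$ have $a=1$ and are due to [DM]. The other cases of (I) are:

| $(g,n)$ | (0,6) | (1,4) | (2,2) | (3,0) | (0,7) | (1,5) | (2,3) | (3,1) |
|---|---|---|---|---|---|---|---|---|
| $(a,d)$ | (2,3) | (3,4) | (5,5) | (9,6) | (4,4) | (6,5) | (9,6) | (13,7) |

In case (II), $(a,d)=(11,3)$. In case (III), $(a,d)=(4,2)$.

**Corollary B.**

1. *The quantum representations of $\Gamma_{3,0}$ at level 5 and of $\Gamma_{2,0}$ at level 7 have thin image.*
2. *In every case of Theorem A, the group $\Gamma/\Gamma[p]$ is linear, hence residually finite. It is virtually the fundamental group of a compact aspherical Kähler manifold of complex dimension $d$.*
3. *Let $B$ be the Burnside-type quotient of the genus 3 surface group by the fifth powers of all simple loops, as in [FL]. The level 5 quantum representation of $B$ has central kernel.*

The next result settles a problem in topological quantum computation [RW, §5.5.1], as conjectured by Cui, Tian, Vasquez, Wang and Wong [CTVWW]. Six Fibonacci anyons of trivial total charge have state space $(\mathbb C^2\otimes\mathbb C^2)\oplus\mathbb C$. A braid is *leakage-free* if it preserves the two-qubit summand.

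**Theorem C.** *Every leakage-free braid of six Fibonacci anyons acts on the two qubits as $A_1\otimes A_2$ or $\mathrm{SWAP}\circ(A_1\otimes A_2)$. In particular, it is not entangling.*

**Method.** We show that $\rho$ carries a variation of Hodge structure with Hodge numbers $(1,d,a-1)$. Its first Hodge line defines a map to $\mathbb P(V)$. After elliptic tails are contracted, this map is a spacelike immersion of the largest possible dimension. Completeness then forces it to be injective.

The last step is a complex analogue of the graph property of spacelike submanifolds in real pseudo-hyperbolic space [Me, CTT]. Godfard [Go] proved that quantum representations carry Hodge structures in general. We give a direct construction in our cases, which also supplies the degrees we need. The contraction of elliptic tails, and the idea of testing characteristic classes on boundary curves, come from [DM].

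The argument needs a Hodge structure with at most three pieces and $d$-dimensional middle piece. It does not decide the two questions for other closed surfaces or levels.

## 2. Spacelike immersions of maximal dimension

Let $h$ be a Hermitian form on $V$ with $a\ge1$ positive and $d$ negative squares. Let $\mathbb P_+\subset\mathbb P(V)$ be the set of positive lines. The tangent space $\operatorname{Hom}(\ell,\ell^\perp)$ at $\ell$ carries the form $\varphi\mapsto-h(\varphi v,\varphi v)$, where $v\in\ell$ and $h(v,v)=1$. A smooth map to $\mathbb P_+$ is *spacelike* if it pulls this form back to a Riemannian metric.

**Proposition 2.1.** *Let $Y$ be a connected manifold of real dimension $2d$. Let $\Phi:Y\to\mathbb P_+$ be spacelike, with complete induced metric. Then $\Phi$ is injective and proper, and $Y$ is diffeomorphic to $\mathbb R^{2d}$.*

*Moreover, if a diffeomorphism $\gamma$ of $Y$ satisfies $\Phi\gamma=A\Phi$ for some $A\in PU(h)$ of finite order, then its fixed set is a connected submanifold.*

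*Proof.* Choose an orthogonal splitting $V=V_+\oplus V_-$ into positive and negative subspaces, with norms given by $\pm h$. Consider the circle bundle
$$\widehat Y=\{(y,v):v\in\Phi(y),\ h(v,v)=1\}$$
and the map $\pi:\widehat Y\to V_-$, $(y,v)\mapsto v_-$. Call a tangent vector $(\dot y,\dot v)$ *horizontal* if $h(\dot v,v)=0$. Each horizontal space projects isomorphically to $T_yY$, and on it
$$|\dot v_-|^2=|\dot y|^2+|\dot v_+|^2\ge|\dot y|^2. \tag{1}$$
Since $\dim_{\mathbb R}V_-=2d$, the differential of $\pi$ maps each horizontal space isomorphically onto $V_-$.

Smooth paths in $V_-$ therefore have unique local horizontal lifts. By (1), a lift projects to a path in $Y$ that is no longer than the original path. Completeness implies that lifts exist for all time. Lifting the segments from $0$ to $u\in V_-$ gives a diffeomorphism
$$\pi^{-1}(0)\times V_-\longrightarrow\widehat Y,$$
whose inverse is obtained by lifting the segments backwards. It is equivariant for scalar multiplication by $U(1)$.

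Since $\widehat Y$ is connected, $\pi^{-1}(0)$ is a nonempty connected 1-manifold. The circle acts freely on it, so it is a single orbit, say that of $(y_0,v_0)$. This has two consequences.

* Radial lifting from $(y_0,v_0)$ gives a diffeomorphism $V_-\to Y$.
* The point $y_0$ is the only point $y$ with $\Phi(y)\subset V_+$.

Every positive line lies in some $V_+$, so $\Phi$ is injective. By (1), $\operatorname{dist}(y,y_0)\le|v_-|$ for $(y,v)\in\widehat Y$, so $\Phi$ is proper.

For the last assertion, choose the splitting to be $A$-invariant. Then $\gamma y_0=y_0$, and we can lift $A$ to an element of $U(h)$ fixing $v_0$. The diffeomorphism $V_-\to Y$ conjugates $\gamma$ to the linear map $A|_{V_-}$. ∎

## 3. The representations and the parameter space

From now on we are in one of the cases of Theorem A. Write $e(x)=\exp(2\pi ix)$.

### 3.1. Facts from skein theory

We label the colour $2j$ by its *spin* $j\in\{0,\dots,(p-3)/2\}$. Marked points have spin 1. A triple of spins is *admissible* if it satisfies the triangle inequalities and its sum is at most $p-2$. Let $\omega$ be the fourth power of the Kauffman parameter. It is a primitive $p$-th root of unity. We use the following standard facts [BHMV].

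**(Q1)** A pants decomposition $P$ gives a basis of $V$ indexed by the colourings of its curves that are admissible on each pair of pants. This basis is orthogonal for the invariant Hermitian form. The twist $T_c$, for $c\in P$, acts by $\mu_j=\omega^{j(j+1)}$ on vectors with spin $j$ on $c$. The numbers $\mu_j$ are distinct.

**(Q2)** Let $\sigma$ be a multicurve with $d-1$ components. Exactly one complementary piece $\Sigma$ is not a pair of pants. It is a four-holed sphere or a one-holed torus. Then $V$ is a direct sum, over colourings of $\sigma$, of the *local representations* of $\Sigma$ with the resulting boundary spins. We denote these by $U(j_1j_2j_3j_4)$ for the sphere and $U(j)$ for the torus.

**(Q3)** The local representations have these properties.

* On a four-holed sphere, the twists with eigenvalues $\mu_j$ satisfy the lantern relation exactly.
* In $U(iiii)$, the norm of the basis vector of spin $j$ has the sign of $\omega^{-j}+\dots+\omega^j$, up to a common sign.
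* In $U(1111)$, a half twist acts by $(-1)^j\omega^{j(j+1)/2}$, up to a common scalar. The spin 0 vector for one curve has all coordinates nonzero in the basis for a curve meeting it twice.
* The form on $U(0)$ is definite.

**(Q4)** Different choices of $\omega$ give Galois conjugate representations, and one of them is unitary. Hence the kernel does not depend on $\omega$, and the restriction to any subgroup is semisimple.

We choose $\omega$, two spins $s,s'$, and a weight $w$ on the admissible triples that occur in our cases:

| | $\omega$ | $(s,s')$ | $w(111)$ | $w(112)$ | $w(122)$ | $w(0jj)$ |
|---|---|---|---|---|---|---|
| $p=5$ | $e(2/5)$ | $(1,0)$ | $0$ | | | $1/2$ |
| $p\equiv3\pmod 4$ | $e\big(\frac{p+1}{4p}\big)$ | $(1,2)$ | $0$ | $1/2$ | $1$ | $1$ |
| $p\equiv1\pmod 4$, $p>5$ | $e\big(\frac{p-1}{4p}\big)$ | $(2,1)$ | $1$ | $1/2$ | $0$ | $1$ |

In every row,
$$\mu_{s'}/\mu_s=e(1/p). \tag{2}$$

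The *ground colouring* of $P$ gives spin $s$ to every curve. Call its basis vector $v_\emptyset$. The *height* of a colouring is the sum of $w$ over all pairs of pants, minus the same sum for the ground colouring.

A *stem* is a curve bounding a one-holed torus without marked points. A *loop* of $P$ is a curve whose two sides lie on the same pair of pants. The third boundary curve of that pair of pants is the stem of the loop.

**Lemma 3.1.** *All heights lie in $\{0,1,2\}$, and only $v_\emptyset$ has height 0. There are exactly $d$ basis vectors $v_c$ of height 1, one for each $c\in P$. The colouring of $v_c$ is obtained from the ground colouring by giving $c$ spin $s'$. If $p=5$ and $c$ is a loop, its stem also receives spin $s'$.*

*Proof.* In case (I), the edges of spin 0 in the dual graph form a subgraph with all valences equal to 1 or 3. It has an even number of vertices, at most $2g-2+n\le5$, and the height is half this number. Suppose it has two vertices. They cannot both be trivalent, since $(g,n)\ne(2,0)$. So it is a single edge, or a loop with its stem.

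In case (II), a colouring $(i,j,k)$ of the theta graph has height $2w(ijk)$. A colouring of the other graph, with loops $i,j$ and stem $k$, has height $w(iik)+w(jjk)$. The triple $(222)$ is not admissible, and the claim follows from the table.

In case (III), the colourings are $(s,s)$, $(s,s')$, $(s',s)$, $(s',s')$, $(0,1)$ and $(1,0)$. Their heights are $0,1,1,2,2,2$. ∎

### 3.2. The manifold $X$

Let $\overline{\mathcal T}$ be the augmented Teichmüller space of $S$, and put
$$G=\Gamma/\Gamma[p],\qquad X=\overline{\mathcal T}/\Gamma[p].$$
Thus $X/G$ is the Deligne–Mumford space $\overline M_{g,n}$. We recall the local structure; see [HK], [DM, §2] and [EF].

Let $x\in\overline{\mathcal T}$ have pinched curves $c_1,\dots,c_k$. A neighbourhood of $x$, divided by $\langle T_{c_1}^p,\dots,T_{c_k}^p\rangle$, has complex coordinates $z_1,\dots,z_d$. For $i\le k$, the function $z_i^p$ is the plumbing parameter of $c_i$, and $T_{c_i}$ multiplies $z_i$ by $e(1/p)$. This fixes our sign convention for twists; the opposite convention replaces $\omega$ by $\omega^{-1}$. The finite group
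$$G_x=\operatorname{Stab}_\Gamma(x)/\langle T_{c_1}^p,\dots,T_{c_k}^p\rangle$$
acts on this chart. Locally, $X$ is the quotient of the chart by $\ker(G_x\to G)$.

**Lemma 3.2.** *The space $X$ is a simply connected complex manifold on which $G$ acts properly and cocompactly. Some normal subgroup $G_0$ of finite index acts freely, and $X/G_0$ is projective.*

*Proof.* Let $S^\circ$ be the punctured surface. We claim that each $G_x$ injects under
$$G\to PGL(V)\times\operatorname{Aut}H_1(S^\circ;\mathbb Z/p).$$
An element of $\operatorname{Stab}_\Gamma(x)$ acting trivially on this homology is a multitwist in the $c_i$ [Iv, Ch. 1]. Extend the $c_i$ to a pants decomposition, and compare the eigenvalues of the multitwist on $v_\emptyset$ and on the $v_c$, treating loops last. By (2), it acts as a scalar only if all its exponents are divisible by $p$. This proves the claim, so $X$ is smooth.

Selberg's lemma now gives $G_0$. The quotient $X/G_0$ is finite over $\overline M_{g,n}$, hence projective. Finally, the complement of the boundary in $X$ has fundamental group $\Gamma[p]$. This group is generated by meridians of the boundary, so $X$ is simply connected. ∎

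A pants decomposition $P$ determines a point $x_P\in X$. A multicurve $\sigma$ as in (Q2) determines a holomorphic immersion $C_\sigma\to X$, which we call a *boundary curve*. Here $C_\sigma$ is the universal cover of the orbifold $\overline{\mathcal M}_{0,4}$ or $\overline{\mathcal M}_{1,1}$ with additional ramification of order $p$ at the boundary. Its *cusps* are the points given by pants decompositions containing $\sigma$.

Degrees of equivariant bundles on $C_\sigma$ are computed on this orbifold. In particular, the degree $\chi$ of $TC_\sigma$ is
$$\chi=-1+\frac3p\quad\text{(sphere)},\qquad \chi=-\frac1{12}+\frac1{2p}\quad\text{(torus)}.$$

## 4. Hodge structures on boundary curves

Let a group act on a complex manifold $M$ and projectively on a vector space $U$. A *Hodge structure* consists of an invariant Hermitian form $h$ on $U$ and an equivariant smooth orthogonal splitting $M\times U=\bigoplus U^k$, with two properties. First, $(-1)^kh$ is positive on $U^k$. Second, the trivial connection has the form
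$$D=\nabla+\theta+\theta^*,$$
where $\nabla$ preserves the splitting, $\theta$ is a $(1,0)$-form mapping $U^k$ to $U^{k+1}$, and $\theta^*$ is its adjoint for the positive metric $\bigoplus(-1)^kh$. The bundles $U^k$ and the form $\theta$ are holomorphic for $\nabla^{0,1}$. The first piece is a holomorphic subbundle of $M\times U$.

We use the following results of Corlette and Simpson [Co, S1]; see [S2] for orbifolds. Assume that the quotient of $M$ is finitely covered by a compact Kähler manifold, and that $U$ is semisimple. Metrics are normalized to have determinant one, so projective actions on them make sense.

**(H1)** There is an equivariant harmonic metric. It gives a decomposition $D=\nabla+\theta+\theta^*$, with $\nabla$ unitary and $\theta$ holomorphic, such that $D_t=\nabla+t\theta+t^{-1}\theta^*$ is flat for $|t|=1$. The pair $(\nabla,\theta)$ is independent of the harmonic metric. Holomorphic pullbacks of harmonic metrics are harmonic, and so is the metric of a Hodge structure.

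**(H2)** If an equivariant bundle endomorphism $u$ satisfies $D_t\circ u=u\circ D$, then $\nabla u=0$ and $u\theta=t\theta u$.

**(H3)** An irreducible rigid representation has a Hodge structure with consecutive indices. On a curve, if this structure has more than one piece, then the first piece has positive degree and the last has negative degree.

**Proposition 4.1.** *Every local representation $U$ occurring in $V$ has a Hodge structure on $C_\sigma$ whose grading at every cusp is the grading by height.*

*Let $\delta(U)$ be the degree of its first piece. Apart from the cases in the table, there is only one piece, and $\delta(U)=0$. In the rows marked "yes", $\theta$ identifies $TC_\sigma$ with the bundle of homomorphisms from the first piece to the second.*

| $U$ | level | ranks | $\delta(U)$ | isomorphism |
|---|---|---|---|---|
| $U(1111)$ | $p=5$ | $1,1$ | $1/5$ | yes |
| $U(1112)$ | $p\ge7$ | $1,1$ | $\frac{p-3}{2p}$ | yes |
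| $U(1122)$ | $p=7$ | $1,1$ | $1/7$ | |
| $U(1)$ | $p=7$ | $1,1$ | $1/168$ | yes |
| $U(1111)$ | $p\equiv3\pmod4$ | $1,1,1$ | $\frac{p-1}{2p}$ | yes |
| $U(1111)$ | $p\equiv1\pmod 4$, $p>5$ | $1,2$ | $\frac{p-5}{2p}$ | |

*Proof.* The pants outside $\Sigma$ shift all heights in $U$ by a constant. So it is enough to consider the weights of the pants inside $\Sigma$.

*One piece.* A nonzero space $U(0ijk)$ has rank one. Its weight $w(0ii)+w(ijk)$ is the same at all cusps. The spaces $U(1)$ for $p=5$ and $U(2)$ for $p=7$ also have rank one. The spaces $U(0)$, and $U(2222)$ for $p=7$, are definite by (Q3), and in each of them all basis vectors have the same weight. In these cases take the constant Hodge structure. The remaining local representations are those in the table.

*Rank two on the sphere.* At each of the three cusps, order the two basis vectors by weight. Their weights differ by 1, and the lower weight is the same at all three cusps. Write the ratio of the second twist eigenvalue to the first as $e(k_i/p)$. In the first two rows, (2) gives $(k_1,k_2,k_3)=(1,1,1)$. In the third row, $\mu_0/\mu_1=e(3/7)$ gives $(3,1,1)$.

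In each case $k=\sum k_i$ is odd and less than $p$. Put $\delta=(p-k)/(2p)\in\frac1p\mathbb Z$. By the lantern relation, we can multiply the three twists by $p$-th roots of unity so that their product is 1 and their eigenvalues are
$$\big(1,e(k_1/p)\big),\qquad\big(1,e(k_2/p)\big),\qquad\big(x,x\,e(k_3/p)\big),$$
with $x^p=1$. Taking determinants gives $x=e(\delta)$.

No product of three eigenvalues, one from each pair, equals 1. Hence the representation is irreducible. By Riemann's rigidity theorem, it is the monodromy of the hypergeometric equation with exponents
$$(0,k_1/p),\qquad(0,k_2/p),\qquad(\delta,\delta+k_3/p).$$
Its Schwarz triangle is hyperbolic, with angles $\pi k_i/p$. The Schwarz map is thus an equivariant holomorphic map from $C_\sigma$ to a disc in $\mathbb P(U)$, which is the same as a Hodge structure with ranks $1,1$.

This map has local degree $k_i$ at the $i$-th cusp and is unramified elsewhere. By equivariance it sends each cusp to the first eigenline. Counting ramification gives
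$$-2\delta(U)=\chi+\sum_i\frac{k_i-1}{p},$$
so $\delta(U)=\delta$.

*Rank two on the torus.* For $p=7$, the space $U(1)$ has spins $1,2$, of weights $0,1$, and the eigenvalue ratio is $e(1/7)$. Lift it to a linear representation of the braid group $B_3$, with standard generators $T,T'$.

If it were reducible, the braid relation would make the diagonals of $T$ and $T'$ equal in a triangular basis. Then the boundary twist $(TT')^6$ would have eigenvalue ratio $e(12/7)$, although it is scalar. So $U(1)$ is irreducible.

An irreducible two-dimensional representation of $B_3$ is determined by the eigenvalues of $T$. Hence $U(1)$ is projectively the uniformizing representation of the $(2,3,7)$ triangle group. Uniformization gives the required Hodge structure, with $\delta(U)=-\chi/2=1/168$.

*Rank three.* Let $U=U(1111)$ with $p\ge7$. In any decomposition of $U$ into invariant subspaces, one summand contains the spin 0 vector for a given curve. By (Q1) and (Q3), this summand is all of $U$. So $U$ is irreducible.

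Half twists extend $U$ to a projective representation of the $(2,3,2p)$ triangle group. Conjugacy classes in $PGL_3$ have dimension at most 6, and those of involutions have dimension 4. Weil's formula [We] therefore gives
$$\dim H^1(\mathfrak{sl}(U))\le 4+6+6-2\cdot 8=0.$$
By (H3), $U$ has a Hodge structure that is equivariant for the triangle group. Its Hermitian form is a real multiple of the skein form. By (Q3), spins 0 and 1 have one sign and spin 2 has the other. In particular there are at least two pieces.

At a cusp, the half twist multiplies the local coordinate by $e(1/(2p))$. Up to a common scalar it acts on spin $j$ by $e(\varepsilon_j/(2p))$, where
$$\varepsilon_s=0,\qquad\varepsilon_{s'}=1,\qquad\varepsilon_0=m:=\begin{cases}(p-1)/2,&p\equiv3\pmod 4,\\(p+3)/2,&p\equiv1\pmod4.\end{cases}$$
These eigenvalues are distinct, so at a cusp each Hodge piece is spanned by basis vectors.

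Suppose that the first piece is a line $L$, of spin $j$ at the cusps. Let $r,r'\in(0,2p)$ represent the two differences $\varepsilon_i-\varepsilon_j$, $i\ne j$, modulo $2p$. For a local holomorphic frame $f$ of $L$, the Wronskian $f\wedge f'\wedge f''$ defines a section of $K_{C_\sigma}^3\otimes L^{-3}$. It is nonzero by irreducibility.

Near a cusp, normalize the spin $j$ coordinate of $f$ to be 1. The other coordinates vanish to orders congruent to $r,r'$ modulo $2p$. So the Wronskian vanishes to order $r+r'-3$ plus a nonnegative multiple of $2p$. Counting its zeros gives
$$3\deg L=3-\frac{3(r+r')}p-\nu, \tag{3}$$
where $\nu$ is the degree of an effective integral divisor on $\overline M_{0,4}$. This divisor is invariant under the group $\mathfrak S_3$ permuting the cusps.

Since $\deg L>0$, we get $r+r'<p$, which forces $j=s$. Applying the same argument to the dual shows that if the last piece is a line, then it has spin 0 and $m+(m-1)<p$.

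If $p\equiv3\pmod4$ and there were only two pieces, the piece of rank one would have spin 2, because of the signs. We have just excluded this. So there are three pieces, with spins $1,2,0$ in that order. If $p\equiv1\pmod4$, then $2m-1>p$, so the last piece is not a line. The ranks are then $1,2$, and the first piece has spin 2. Both gradings agree with the weights.

Finally, put $r+r'=1+m$ in (3). Positivity of $\deg L$ gives $\nu<3/2$. As $\mathfrak S_3$ has no fixed point on $\overline M_{0,4}$, we must have $\nu=0$. Thus $\deg L=1-(1+m)/p$, as stated in the table.

Also, $\nu=0$ implies that $f\wedge f'$ never vanishes. Away from the cusps the Wronskian is nonzero, and at a cusp one coordinate vanishes to order exactly 1. This gives the asserted isomorphism. ∎

## 5. The Hodge structure on $X$

**Proposition 5.1.** *There is a $G$-equivariant Hodge structure*
$$X\times V=E^0\oplus E^1\oplus E^2$$
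*with ranks $1,d,a-1$. On each boundary curve its grading is the direct sum of those of Proposition 4.1.*

*Proof.* Take an equivariant harmonic metric on $X\times V$. Fix $t$ of modulus one that is not a root of unity. For a pants decomposition $P$, let $H_P\in\operatorname{End}V$ multiply each basis vector by its height. Since $X$ is simply connected and $D,D_t$ are flat, there is a unique bundle endomorphism $u_P$ with
$$D_t\circ u_P=u_P\circ D,\qquad u_P(x_P)=t^{H_P}.$$

On a boundary curve $C_\sigma$, Proposition 4.1 and (Q2) give a Hodge structure on $V$. Let $H_\sigma$ be its grading operator. By the uniqueness in (H1), its pair $(\nabla,\theta)$ is the pullback of the pair on $X$. Hence $t^{H_\sigma}$ intertwines $D$ and $D_t$ along $C_\sigma$. It equals $t^{H_P}$ at each cusp $P\supset\sigma$, so it is the pullback of $u_P$ for every such $P$.

It follows that $u_P=u_{P'}$ whenever $P$ and $P'$ share $d-1$ curves. The pants graph is connected [HT], so $u=u_P$ is independent of $P$. An element $\gamma\in\Gamma$ carries $u_P$ to $u_{\gamma P}$, so $u$ is equivariant.

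By (H2), $\nabla u=0$ and $u\theta=t\theta u$. Let $E^k$ be the eigenbundle of $u$ for $t^k$. These bundles are $\nabla$-parallel and satisfy $\theta E^k\subset E^{k+1}$. Their ranks are given by Lemma 3.1.

At $x_P$, the twists in $P$ preserve the harmonic metric, and the basis lines are their joint eigenspaces. So the $E^k$ are orthogonal at $x_P$, and hence everywhere. Multiplying the metric on $E^k$ by $(-1)^k$ gives an invariant $D$-parallel Hermitian form $h$. ∎

The form $h$ has signature $(a,d)$. The line $E^0$ defines an equivariant holomorphic map
$$\Phi:X\to\mathbb P_+.$$
Its differential takes values in $W=\operatorname{Hom}(E^0,E^1)$ and equals
$$\kappa=\theta|_{E^0}:TX\to W.$$
Both bundles have rank $d$. Since $h$ is negative on $E^1$, the map $\Phi$ is spacelike wherever $\kappa$ is invertible.

## 6. The critical locus

For $p=5$, let $\Delta\subset X$ be the reduced divisor of points where a stem is pinched. For $p\ge7$, put $\Delta=\emptyset$.

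Suppose $p=5$ and exactly $k$ stems are pinched at $x$. We can vary the $k$ elliptic tails while fixing the rest of the stable curve. Since the $(2,3,5)$ triangle group is finite, this gives a holomorphic immersion $(\mathbb P^1)^k\to X$. Let $Q_x$ be its image. Exactly $k$ stems are pinched at every point of $Q_x$.

A harmonic metric on a trivial local system over $(\mathbb P^1)^k$ is constant. Therefore
$$E^0,\ E^1,\ E^2\ \text{ are constant along } Q_x. \tag{4}$$

**Proposition 6.1.** *The divisor of $\det\kappa$ is $\Delta$.*

*Proof.* In each of our cases there is a pants decomposition $P$ without loops. The tangent space at $x_P$ is the direct sum of the tangent lines to the $d$ boundary curves $C_{P\setminus c}$. On each of these curves, the local representation containing $v_\emptyset$ is marked "yes" in Proposition 4.1. So $\kappa$ maps the $c$-th tangent line onto $\operatorname{Hom}(\mathbb Cv_\emptyset,\mathbb Cv_c)$. Thus $\det\kappa$ is not identically zero.

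By (4), $\det\kappa$ vanishes on $\Delta$. Hence $Z=\operatorname{div}(\det\kappa)-\Delta$ is effective. We show that it has degree zero on each boundary curve $C_\sigma$, that is,
$$\deg W-\deg TX=\deg\mathcal O(\Delta). \tag{5}$$

For $c\in\sigma$, let $N_c$ be the normal line corresponding to the node $c$. Let $b_c\in\{0,1,2\}$ be the number of sides of $c$ facing $\Sigma$. The bundle $N_c^{\otimes p}$ is the tensor product of the tangent lines to the two branches at the node. A cotangent line has degree 1 on $\overline{\mathcal M}_{0,4}$ and degree $1/24$ on $\overline{\mathcal M}_{1,1}$. Hence
$$\deg TX=\chi+\sum_{c\in\sigma}\deg N_c,\qquad \deg N_c=\begin{cases}-b_c/p&\text{(sphere)},\\-b_c/(24p)&\text{(torus)}.\end{cases}$$

To compute $\deg W$, let $U$ be the local summand containing $v_\emptyset$. The second piece of $U$ contributes $\chi$. A line of $E^1$ that is the first piece of another summand $U'$ contributes $\delta(U')-\delta(U)$.

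*Case (III).* Here $\sigma$ is a single curve, and $\deg TX=\chi-1/p$. The pair $(U,U')$ is $(U(1111),U(1112))$ if $p\equiv3\pmod4$, and the reverse pair if $p\equiv1\pmod4$. In both cases $\delta(U')-\delta(U)=-1/p$, which proves (5).

*Case (II), sphere.* Both curves of $\sigma$ have $b_c=2$, so $\deg TX=\chi-4/7$. We have $U=U(1111)$, and two copies of $U(1122)$ contribute $1/7-3/7$ each. This proves (5).

*Case (II), torus.* Now $\sigma$ consists of a stem and the loop on its other side, so $\deg TX=\chi-1/168$. We have $U=U(1)$. Giving that loop spin 2 produces another copy of $U(1)$, which contributes 0. Giving the stem spin 2 produces $U(2)$, which contributes $-1/168$. This proves (5).

*Case (I), torus.* The Hodge structure is constant, so $\deg W=0$. Also $\deg TX=1/60-1/120=1/120$. The only contribution to $\deg\mathcal O(\Delta)$ is the normal line of the stem $\partial\Sigma$, of degree $-1/120$. This proves (5).

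*Case (I), sphere.* Put $b=\sum b_c$. Let $l\in\{0,1\}$ be the number of curves with $b_c=2$, and let $\tau$ be the number of stems in $\sigma$ adjacent to $\Sigma$. Then $\deg TX=-(2+b)/5$.

Choose a cusp $P=\sigma\cup\{c_0\}$ such that $c_0$ is not a stem. The vector $v_{c_0}$ contributes $\chi=-2/5$. Any other $v_c$ has spin 1 on $c_0$. If it has spin 1 on all of $\partial\Sigma$, it spans the first piece of a copy of $U(1111)$ and contributes 0. Otherwise it spans a summand of rank one and contributes $-1/5$. The second alternative occurs for the $b-l$ curves adjacent to $\Sigma$, and for the $\tau$ loops whose stems are adjacent to $\Sigma$. Therefore
$$\deg W=-\frac{2+b-l+\tau}5,\qquad \deg W-\deg TX=\frac{l-\tau}5.$$
On the other side of (5), the stems in $\sigma$ contribute $-\tau/5$ through their normal lines. Exactly $l$ of the three cusps pinch a new stem, and each of these contributes $1/5$. This proves (5).

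The class of $Z$ on $X/G_0$ is invariant under $G/G_0$, so it comes from $H^2(\overline M_{g,n};\mathbb Q)$. A class in this group that vanishes on all one-dimensional boundary strata is zero. Indeed, by [AC, §2], restriction of $H^2$ to the normalized boundary is injective when $d\ge3$, and $H^1$ always vanishes. Induction and the Künneth formula reduce the assertion to $\overline M_{0,5}$ and $\overline M_{1,2}$, whose second homology is spanned by boundary curves.

Thus $Z$ defines an effective, rationally null-homologous divisor on the projective manifold $X/G_0$. It must be zero. ∎

## 7. Contracting elliptic tails

The contraction in the next statement was introduced in [DM]. We construct it from $\Phi$.

**Proposition 7.1.** *There are a complex manifold $Y$ of dimension $d$ and a proper $G$-equivariant holomorphic surjection $X\to Y$, which is an isomorphism off $\Delta$, such that $\Phi$ descends to a holomorphic spacelike immersion $Y\to\mathbb P_+$.*

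*Proof.* If $\Delta$ is empty, take $Y=X$. Otherwise $p=5$. Let $x$ be a point with $k$ pinched stems, and put $Q=Q_x$.

By Proposition 6.1, $\det\kappa$ is locally a unit times $z_1\cdots z_k$. Hence $\kappa_x$ has corank at most $k$, and by (4) the corank is exactly $k$. Near $x$, the fibre of $\Phi$ therefore lies in a $k$-dimensional submanifold. It also contains a $k$-dimensional branch of $Q$, so the two coincide. This holds at every point of $Q$. Thus $Q$ is open in the fibre of $\Phi$ and is a compact connected component of it.

Choose $v_0$ spanning $E^0_x$. On the affine chart $\{h(v,v_0)\ne0\}$ of $\mathbb P(V)$, consider the projection
$$\lambda([v])=\operatorname{pr}_{E^1_x}(v)/h(v,v_0)\in E_x^1\cong\mathbb C^d,$$
and put $\psi=\lambda\circ\Phi$. By (4), the differential of $\lambda$ is invertible on $W$ along $Q$, and hence near $Q$. There $\psi$ has critical locus $\Delta$, and the preceding argument shows that $Q$ is open in $\psi^{-1}(0)$.

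Take a small relatively compact neighbourhood $O$ of $Q$ with $\overline O\cap\psi^{-1}(0)=Q$. Take a ball $\mathbb B$ about 0 disjoint from $\psi(\partial O)$. Let $O_Q$ be the component of $O\cap\psi^{-1}(\mathbb B)$ containing $Q$. Then $\psi:O_Q\to\mathbb B$ is proper, and $O_Q$ is a union of sets $Q_y$.

The set $R=\psi(\Delta\cap O_Q)$ is analytic by Remmert's theorem. It has codimension at least 2, because $\Delta$ is covered by positive-dimensional sets $Q_y$ on which $\psi$ is constant. Hence $\mathbb B\setminus R$ is simply connected. The map
$$O_Q\setminus\psi^{-1}(R)\to\mathbb B\setminus R$$
is a connected unramified covering, so it is an isomorphism.

Thus $\psi$ is a proper modification of the ball. Its fibres are connected, and holomorphic functions on $O_Q$ descend to $\mathbb B$. In particular $\Phi=\phi\circ\psi$ for a holomorphic map $\phi$ on $\mathbb B$. Since $\lambda\circ\phi$ is the identity, $\phi$ is an embedding. The fibres of $\psi$ are therefore exactly the sets $Q_y\subset O_Q$.

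Let $Y$ be the quotient of $X$ obtained by collapsing each $Q_y$ to a point. The neighbourhoods $O_Q$ can be chosen arbitrarily small, so $Y$ is Hausdorff. The balls $\mathbb B$ give compatible complex charts. In these charts $X\to Y$ is proper and $\Phi$ descends to the immersion $\phi$.

At the image of a point $y\notin\Delta$, the tangent space of this immersion is $W_y$. By continuity the same holds for every $y\in X$. Hence the immersion is spacelike. ∎

## 8. Proofs of the main results

**Proof of Theorem A.** The group $G$ acts properly and cocompactly on $Y$. It preserves the Kähler metric induced by $\Phi$, so this metric is complete. By Proposition 2.1, the map $Y\to\mathbb P_+$ is injective and proper, and $Y$ is diffeomorphic to $\mathbb R^{2d}$.

Suppose $\rho(\gamma)=1$. By injectivity, $\gamma$ acts trivially on $Y$, and hence on $X$. So, modulo $\Gamma[p]$, it is an automorphism of a generic smooth pointed curve. In cases (I) and (III), such a curve has no nontrivial automorphism. In case (II), its only nontrivial automorphism is the hyperelliptic involution. This involution lies in $\ker\rho$, because it is central and $\rho$ is irreducible [LW]. This proves part 1.

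Both the action on $Y$ and the map $Y\to\mathbb P_+$ are proper. Hence $\rho(\Gamma)$ is discrete in $PU(h)=PU(a,d)$. This proves part 2, and shows that $\rho(\Gamma)$ has virtual cohomological dimension $2d$.

Suppose that $\rho(\Gamma)$ has finite index in $\Lambda$. By Borel density it is irreducible, so $h$ is a real multiple of the skein form. That form is definite at one place, so $\Lambda$ is a cocompact lattice in a product of projective unitary groups. One factor is $PU(a,d)$, whose symmetric space has dimension $2ad$. Thus $\Lambda$ has virtual cohomological dimension at least $2ad$. This forces $a=1$ and proves part 3. ∎

**Proof of Corollary B.** Part 1 follows from Theorem A(3) and Zariski density [LW, F1]; see also [F2, §2.1].

For part 2, Theorem A(1) shows that $G$ embeds in $PGL(V)\times\operatorname{Aut}H_1(S;\mathbb Z/p)$, since the second factor detects the hyperelliptic involution. So $G$ is linear. A torsion-free subgroup of finite index acts freely and cocompactly on the contractible Kähler manifold $Y$.

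For part 3, the point-pushing map $B\to\Gamma_{3,1}/\Gamma_{3,1}[5]$ has central kernel [AF, Proposition 3]. By Theorem A, $\rho$ is faithful on the target. ∎

**Proof of Theorem C.** Take $p=5$ and $(g,n)=(0,6)$. There are no stems, so $Y=X$. Up to phases and Galois conjugation, the anyon representation is the extension of $\rho$ to mapping classes that permute the marked points.

Let $c$ separate the first three points from the last three. The two-qubit summand and its orthogonal complement are the eigenspaces of $T_c$, with spins 1 and 0. If $\beta$ is leakage-free, then $\rho(\beta)$ preserves both, so
$$\rho(T_{\beta(c)})=\rho(T_c).$$
By Theorem A, $T_{\beta(c)}=T_c$ in $G$.

By Proposition 2.1, the fixed set $F\subset X$ of this element is a connected complex submanifold. It is not all of $X$. Let $D_c\subset X$ be the image of the locus where $c$ is pinched. Both $D_c$ and $D_{\beta(c)}$ are closed analytic hypersurfaces contained in $F$. Hence
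$$D_c=F=D_{\beta(c)}.$$
Looking at a point where only one curve is pinched, we find that $\beta(c)=\eta(c)$ for some $\eta\in\Gamma[5]$.

Thus $\rho(\beta)=\rho(\eta^{-1}\beta)$, and $\eta^{-1}\beta$ preserves $c$. If it preserves both sides of $c$, it is a product of braids supported on the two sides, and acts on the qubits as $A_1\otimes A_2$. Otherwise it is such a product composed with the half twist of all six strands. That half twist acts on the qubits as $\mathrm{SWAP}$, up to a phase [CTVWW, §3]. ∎

## References

[AC] E. Arbarello, M. Cornalba, *Calculating cohomology groups of moduli spaces of curves via algebraic geometry*, Publ. Math. IHÉS 88 (1998).

[AF] J. Aramayona, L. Funar, *Quotients of the mapping class group by power subgroups*, arXiv:1804.10440.

[BHMV] C. Blanchet, N. Habegger, G. Masbaum, P. Vogel, *Topological quantum field theories derived from the Kauffman bracket*, Topology 34 (1995).

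[Co] K. Corlette, *Flat G-bundles with canonical metrics*, J. Differential Geom. 28 (1988).

[CTT] B. Collier, N. Tholozan, J. Toulisse, *The geometry of maximal representations of surface groups into $SO_0(2,n)$*, Duke Math. J. 168 (2019).

[CTVWW] S. Cui, K. Tian, J. Vasquez, Z. Wang, H. Wong, *The search for leakage-free entangling Fibonacci braiding gates*, arXiv:1904.01731.

[DGS] R. Detcherry, P. Godfard, R. Santharoubane, *On the density and surjectivity of SO(3)-Witten–Reshetikhin–Turaev quantum representations*, arXiv:2607.09633.

[DM] B. Deroin, J. Marché, *Toledo invariants of topological quantum field theories*, arXiv:2207.09952.

[DS] R. Detcherry, R. Santharoubane, *On the kernel of SO(3)-Witten–Reshetikhin–Turaev quantum representations*, arXiv:2309.11906.

[EF] P. Eyssidieux, L. Funar, *Orbifold Kähler groups related to mapping class groups*, preprint (2021).

[F1] L. Funar, *Zariski density and finite quotients of mapping class groups*, Int. Math. Res. Not. (2013).

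[F2] L. Funar, *On mapping class group quotients by powers of Dehn twists and their representations*, arXiv:2009.05961.

[FL] L. Funar, P. Lochak, *Profinite completions of Burnside-type quotients of surface groups*, Comm. Math. Phys. 360 (2018).

[GM] P. Gilmer, G. Masbaum, *Integral lattices in TQFT*, Ann. Sci. École Norm. Sup. 40 (2007).

[Go] P. Godfard, *Hodge structures on conformal blocks*, arXiv:2406.07459.

[HK] J. Hubbard, S. Koch, *An analytic construction of the Deligne–Mumford compactification of the moduli space of curves*, J. Differential Geom. 98 (2014).

[HT] A. Hatcher, W. Thurston, *A presentation for the mapping class group of a closed orientable surface*, Topology 19 (1980).

[Iv] N. Ivanov, *Subgroups of Teichmüller modular groups*, Transl. Math. Monogr. 115, AMS, 1992.

[LW] M. Larsen, Z. Wang, *Density of the SO(3) TQFT representation of mapping class groups*, Comm. Math. Phys. 260 (2005).

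[Me] G. Mess, *Lorentz spacetimes of constant curvature*, Geom. Dedicata 126 (2007).

[MR] G. Masbaum, A. Reid, *All finite groups are involved in the mapping class group*, Geom. Topol. 16 (2012).

[RW] E. Rowell, Z. Wang, *Mathematics of topological quantum computing*, arXiv:1705.06206.

[S1] C. Simpson, *Higgs bundles and local systems*, Publ. Math. IHÉS 75 (1992).

[S2] C. Simpson, *Local systems on proper algebraic V-manifolds*, Pure Appl. Math. Q. 7 (2011).

[We] A. Weil, *Remarks on the cohomology of groups*, Ann. of Math. 80 (1964).
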